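\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{\indent\sc Example}
\newtheorem{question}[theorem]{\indent\sc Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title[Neighborhoods of singular hypersurfaces]
{Rigidity of neighborhoods of singular hypersurfaces and Arnol'd's theorem for degenerate tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

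\begin{abstract}
A nodal curve with topologically trivial normal bundle has many inequivalent neighborhoods, and their study involves small divisors. We show that this flexibility disappears in higher dimension: a divisor with topologically trivial normal bundle in a K\"ahler manifold supports a fiber whenever its dual complex has a non-zero cup product in degree one. We also determine the neighborhoods of Mumford's degenerate tori in arbitrary complex manifolds, unconditionally in toric rank at least two and under Brjuno's condition in rank one.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a non-zero effective divisor with compact connected support $|D|$ in a complex manifold $X$, and let $N_{D/X}:=[D]|_{|D|}$ be its normal bundle. We say that $D$ is {\it fibered} if a positive multiple of $D$ is the divisor of a holomorphic function on a neighborhood of $|D|$. Denote by $W(D)$ the space of classes in $H^1(|D|,\Q)$ which vanish on the normalization of $|D|$. For a simple normal crossing divisor, this is the first cohomology of the dual complex. Our first result gives a topological condition which forces $D$ to be fibered.

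\begin{theorem}\label{thm:A}
Let $X$ be a K\"ahler manifold, not necessarily compact, and $D$ a divisor as above such that $N_{D/X}$ is topologically trivial. Assume that $v\cup v'\neq0$ in $H^2(|D|,\Q)$ for some $v,v'\in W(D)$. Then $D$ is fibered.
\end{theorem}

Neither the K\"ahler assumption nor the assumption on the cup product can be omitted (Examples \ref{ex:curve} and \ref{ex:nonK}).

Our second result concerns the higher-dimensional counterparts of cycles of rational curves, namely the central fibers of Mumford's semistable degenerations of complex tori \cite{Mu}. We call them {\it degenerate tori}, and we do not require them to be algebraic. A degenerate torus has a {\it rank} $r\geq1$, the dimension of its toric part. When $r=1$, a topologically trivial normal bundle is described by one {\it multiplier} $t\in\C^*$. These notions and the two standard models below are explained in \S\ref{sec:prelim}. We say that $t$ satisfies {\it Brjuno's condition} if $|t|=1$, $t$ is not a root of unity, and
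\[
\sum_{j\geq0}2^{-j}\log\frac1{d(2^j)}<\infty,\qquad d(m):=\min_{1\leq l\leq m}|1-t^l|.
\]

\begin{theorem}\label{thm:B}
Let $D$ be a degenerate torus of rank $r$, embedded as a hypersurface in a complex manifold $X$.
\begin{enumerate}
\item[(i)] If $r\geq2$, then the germ $(X,D)$ is isomorphic to a fibered model {\rm(Example \ref{ex:fib})}. In particular, $D$ is a fiber of a degeneration of complex tori.
\item[(ii)] If $r=1$, $N_{D/X}$ is topologically trivial, and its multiplier $t$ satisfies Brjuno's condition, then $(X,D)$ is isomorphic to the twisted model {\rm(Example \ref{ex:tw})}. In particular, this germ is determined by $D$ and $t$.
\end{enumerate}
\end{theorem}

The problem of describing the neighborhoods of a compact hypersurface with topologically trivial normal bundle goes back to Arnol'd \cite{A}, who linearized the neighborhoods of elliptic curves under a Diophantine condition. Gong and Stolovitch \cite{GoS} extended this to non-singular tori. Ueda \cite{U1} found a sequence of obstructions to the existence of a flat defining function; see \cite{N} and \cite{CLPT} for non-singular hypersurfaces of any dimension. Nodal curves were treated by Ueda \cite{U2} and Koike \cite{K1}, and Theorem \ref{thm:B} (ii) for $\dim D=1$ and Diophantine $t$ is due to Koike \cite{K2}. To our knowledge, the problem was open for degenerate tori of dimension at least two. Theorem \ref{thm:B} settles it completely for $r\geq2$. For $r=1$, we say nothing about multipliers which violate Brjuno's condition.

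Unlike these results, Theorem \ref{thm:A} and Theorem \ref{thm:B} (i) assume neither an arithmetic condition nor the vanishing of Ueda's obstructions. They may also be compared with two other criteria for a divisor to move. That of Miyaoka \cite{Mi} and Kawamata \cite{Ka} requires a linear equivalence relating $D$ to the canonical divisor. That of Totaro \cite{T} requires three disjoint divisors in a projective variety.

The theorems have the following global consequences.

\begin{corollary}\label{cor}
Let $X$ be a compact connected complex manifold.
\begin{enumerate}
\item[(i)] Assume that $X$ is K\"ahler. Let $D$ be a nef effective divisor with connected support and $c_1([D])^2=0$. If the cup product on $W(D)$ is non-zero, then $D$ is semi-ample.
\item[(ii)] Assume that $X$ contains a degenerate torus $D$ of rank $r\geq2$ as a hypersurface. Then $X$ admits a holomorphic map onto a curve whose smooth fibers are complex tori. If $r=\dim D$, then so does every sufficiently small deformation of $X$.
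\end{enumerate}
\end{corollary}

The hexagonal fiber of the complex six-spheres in \cite{E} and \cite{V1} is a degenerate torus with $r=\dim D=2$. Viaclovsky \cite[\S10]{V2} asks whether the torus fibrations of the six-spheres constructed there survive small deformations. By Corollary \ref{cor}, every torus fibration with a hexagonal fiber does.

The mechanism behind the rigidity is as follows. A suitable class $v\in W(D)$ gives a topologically trivial line bundle on each infinitesimal neighborhood of $D$ on which $[D]$ is trivial. The obstruction to extending this bundle one step further is the cup product of $v$ with Ueda's obstruction. Such bundles always extend, so this product is zero, and two classes $v,v'$ suffice to kill Ueda's obstruction. In rank one there is only one such class and small divisors remain. There, as in \cite{K2}, we reduce the problem to the injectivity of $\varinjlim_VH^1(V,\cO_V)\to H^1(D,\cO_D)$, which we prove by the majorant method of Siegel \cite{S} and Ueda \cite{U1}.

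The paper is organized as follows. In \S\ref{sec:prelim}, we describe the standard models and some cohomology groups. In \S\ref{sec:def}, we give a criterion for the existence of a global defining function. The injectivity just mentioned is the subject of \S\ref{sec:inj}. Theorems \ref{thm:A} and \ref{thm:B} are proved in \S\ref{sec:A} and \S\ref{sec:B}. In \S\ref{sec:app}, we prove Corollary \ref{cor}.

\section{Preliminaries}\label{sec:prelim}

We shrink a neighborhood $V$ of $|D|$ freely, and choose it so that it retracts onto $|D|$. Thus coverings of $|D|$ extend to coverings of $V$.

\subsection{Standard models and some examples}

Fix integers $a\geq0$ and $r\geq1$, and a triangulation $\mathcal T$ of $\R^r$ by unimodular simplices with vertices in $\Z^r$. Let $P$ be the toric manifold whose fan is the cone over $\mathcal T\times\{1\}$, with coordinates $(z,w)\in(\C^*)^r\times\C^*$ on the open orbit. It has one compact toric divisor $P_k$ for each $k\in\Z^r$, and
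\[
{\rm div}\,w=\sum_kP_k,\qquad {\rm div}\,z_\mu=\sum_kk_\mu P_k\quad(1\leq\mu\leq r).
\]
Put $\widetilde D_k:=\C^a\times P_k$ and $\widetilde D:=\bigcup_k\widetilde D_k$. Let $\Pi$ be a free abelian group of rank $2a+r$ with a homomorphism $\Pi\ni\gamma\mapsto\bar\gamma\in\Z^r$. Assume that its image $\Gamma$ has finite index and preserves $\mathcal T$, and denote its kernel by $\Lambda$.

\begin{example}\label{ex:fib}
Let $b\colon\Pi\to\C\{w\}^a$ and $c\colon\Pi\to(\C\{w\}^*)^r$ be homomorphisms such that $\{b_\lambda(0)\mid\lambda\in\Lambda\}$ is a lattice of rank $2a$ in $\C^a$. Let $\Pi$ act on $\{|w|<\varepsilon\}\subset\C^a\times P$ by
\[
\gamma(\zeta,z,w):=\bigl(\zeta+b_\gamma(w),\ c_\gamma(w)\,w^{\bar\gamma}z,\ w\bigr).
\]
For small $\varepsilon$, the action is free and properly discontinuous, and the quotient is a degeneration of complex tori over the $w$-disc. This is Mumford's construction. We call the quotient a {\it fibered model}, and $D:=\widetilde D/\Pi$ a {\it degenerate torus of rank $r$}.
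\end{example}

\begin{example}\label{ex:tw}
Let $D$ be as above with $r=1$. Write $\Pi=\Lambda\oplus\Z\gamma_0$ with $\ell:=\bar\gamma_0>0$. For $t\in{\rm U}(1)$, let $\lambda\in\Lambda$ and $\gamma_0$ act by
\[
\lambda(\zeta,z,w):=(\zeta+b_\lambda(0),\,c_\lambda(0)z,\,w),\qquad
\gamma_0(\zeta,z,w):=(\zeta+b_{\gamma_0}(0),\,w^\ell z,\,tw).
\]
The effect on $(\zeta,|z|,|w|)$ is the same as for $t=1$, so the action is again free and properly discontinuous for small $|w|$. We call the quotient the {\it twisted model} with multiplier $t$. Its divisor $\{w=0\}$ is isomorphic to $D$, as one sees by rescaling each $P_k\cong\mathbb P^1$ separately.
\end{example}

The next two examples concern the assumptions of Theorem \ref{thm:A}.

\begin{example}\label{ex:curve}
Blow up $d^2$ very general points on an irreducible nodal plane curve of degree $d\geq3$. The normal bundle of the strict transform $C$ in the resulting surface $S$ is topologically trivial and of infinite order. For a connected projective manifold $Z$, the divisor $C\times Z\subset S\times Z$ is therefore not fibered, although $\dim W(C\times Z)$, the number of nodes, can be arbitrarily large.
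\end{example}

\begin{example}\label{ex:nonK}
Let $t\in{\rm U}(1)$ be of infinite order. The maps
\[
(z_1,z_2,w)\mapsto(wz_1,\,z_1z_2,\,tw),\qquad(z_1,z_2,w)\mapsto(tz_1,\,wz_2,\,w)
\]
commute. On $(x,y)=(\log|z_1|,\log|z_2|)/\log|w|$ they act by $(x+1,x+y)$ and $(x,y+1)$. This action of $\Z^2$ on $\R^2$ is free, proper and cocompact, and it preserves a unimodular triangulation. The quotient of $\{|w|<1\}\subset P$ contains the compact divisor $D=\{w=0\}$, whose dual complex is a $2$-torus. As in Lemma \ref{lem:coh} below, $H^*(D,\cO_D)=H^*(\Z^2,\C)$, so the cup product on $W(D)$ is non-zero. The normal bundle is topologically trivial and of infinite order, so $D$ is not fibered.
\end{example}

\subsection{Line bundles and cohomologies on a degenerate torus}

Let $D=\widetilde D/\Pi$ be a degenerate torus. The space $\widetilde D$ is simply connected, so $\pi_1(D)=\Pi$. The $\Gamma$-covering $D':=\widetilde D/\Lambda$ has simple normal crossings, with components $D'_k:=\widetilde D_k/\Lambda$. Its closed strata correspond to the simplices of $\mathcal T$. Each of them is a bundle of compact toric manifolds over the complex torus $A:=\C^a/\Lambda$. For a character $\chi\colon\Gamma\to\C^*$, let $\cO_\chi$ be the line bundle on $D$ whose sections are the functions $f$ on $D'$ with $\gamma^*f=\chi(\gamma)f$.

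\begin{lemma}\label{lem:coh}
{\rm(1)} The map $H^1(D,\C)\to H^1(D,\cO_D)$ is surjective, and it is injective on ${\rm Hom}(\Gamma,\C)$. The ring $H^*(D,\cO_D)$ is the exterior algebra on $H^1(D,\cO_D)$.

{\rm(2)} If $\chi\neq1$, then $H^q(D,\cO_\chi)=0$ for all $q$.

{\rm(3)} A line bundle on $D$ whose pull-back to every $D'_k$ is trivial is of the form $\cO_\chi$.
\end{lemma}

\begin{proof}
Resolve $\cO_{D'}$ by the structure sheaves of the closed strata. Each of them has cohomology $H^*(A,\cO_A)$, and $\R^r$ is contractible. Hence $H^*(D',\cO_{D'})=H^*(A,\cO_A)$, with trivial action of $\Gamma$. We obtain a spectral sequence
\[
H^p(\Gamma,\C_{\chi^{-1}})\otimes H^q(A,\cO_A)\Longrightarrow H^{p+q}(D,\cO_\chi),
\]
which gives (2). For $\chi=1$ it is multiplicative. It degenerates because ${\rm Hom}(\Pi,\C)\to{\rm Hom}(\Lambda,\C)\to H^1(A,\cO_A)$ is onto, and (1) follows. In (3), trivializations on the components differ by constants on the compact connected intersections. These constants form a cocycle on $\mathcal T$, so the bundle is trivial on $D'$. It remains to note that $H^0(D',\cO_{D'}^*)=\C^*$.
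\end{proof}

\begin{lemma}\label{lem:N}
Let $D$ be embedded as a hypersurface in a manifold $X$. If $r\geq2$, then $N_{D/X}$ is trivial. If $r=1$ and $N_{D/X}$ is topologically trivial, then $N_{D/X}=\cO_\chi$ for some $\chi$.
\end{lemma}

In the latter case, $t:=\chi(\bar\gamma_0)$ is the multiplier in Theorem \ref{thm:B}.

\begin{proof}
The restriction of $N:=N_{D/X}$ to ${\rm Sing}\,D$ is $\mathcal Ext^1(\Omega_D,\cO_D)$, which does not depend on the embedding (cf.\ \cite{F}). The fibered model shows that it is trivial. Now $N$ has degree zero on each invariant curve of the toric fibers of $D'_k\to A$. For $r=1$ this is assumed, and for $r\geq2$ these curves lie in ${\rm Sing}\,D'$. Thus $N|_{D'_k}$ comes from $A$, and it is trivial because a minimal stratum is a section of $D'_k\to A$. By Lemma \ref{lem:coh} (3), $N=\cO_\chi$. For $r\geq2$, ${\rm Sing}\,D'$ is a connected union of compact varieties. A trivialization of $N|_{{\rm Sing}\,D}$ therefore lifts to a constant function, and $\chi=1$.
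\end{proof}

\subsection{Hodge theory of a normal crossing divisor}\label{sec:MHS}

Let $D=\sum D_i$ be a compact reduced simple normal crossing divisor with K\"ahler components, and $\Delta$ its dual complex. We use the following standard facts; see \cite[\S4]{GrS}. The ring $H^*(D,\Q)$ carries a mixed Hodge structure compatible with the cup product, and
\[
W_0H^q=H^q(\Delta,\Q),\qquad W_{q-1}H^q=\ker\Bigl(H^q(D)\to\bigoplus_iH^q(D_i)\Bigr).
\]
The natural map $H^q(D,\C)\to H^q(D,\cO_D)$ is surjective with kernel $F^1$. In a mixed Hodge structure of weights at most one, $F^1$ contains no non-zero real class.

\section{Existence of a global defining function}\label{sec:def}

For the sake of Corollary \ref{cor}, we allow parameters. Let $s\colon\cX\to\C^d$ be a submersion of complex manifolds, where $d\geq0$, and put $X:=\{s=0\}$. Let $\cD$ be an effective divisor on $\cX$ whose restriction $D$ to $X$ is a compact, connected and reduced hypersurface.

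\subsection{Notation and statement}

Let $V'\to V$ be a Galois covering, with group $G$, of a neighborhood of $D$ in $\cX$, and let $\cD'$ be the pull-back of $\cD$. Let $v\colon G\to\Z$ be a homomorphism, which we also regard as a class in $H^1(D,\Z)$. We say that a divisor $E$ on $V'$ has {\it slope $v$} if
\[
\gamma^*E=E+v(\gamma)\cD'\qquad(\gamma\in G).
\]
Pulling $E$ back by local sections over a fine open covering $\{V_j\}$, we get divisors $E_j$ with $E_i-E_j=v_{ij}\cD$, where the cocycle $\{v_{ij}\}$ represents $v$. Take local equations $e_j$ of $E_j$ and $w_j$ of $\cD$. The functions $g_{ij}:=e_ie_j^{-1}w_j^{-v_{ij}}$ are units, and
\begin{equation}\label{eq:g}
g_{ij}\,g_{jk}\,g_{ik}^{-1}=(w_k/w_j)^{v_{ij}}.
\end{equation}
If $N_{D/X}$ is trivial, we choose the $w_j$ so that $w_i/w_j=1$ on $D$. Then $\{g_{ij}|_D\}$ defines a line bundle $L_E$ on $D$, whose topological type does not depend on the choices. We call $v$ {\it admissible} if $L_E$ is topologically trivial for some $E$ of slope $v$.

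\begin{proposition}\label{prop:def}
Assume that $N_{D/X}$ is trivial and that
\begin{enumerate}
\item[(a)] $H^1(D,\C)\to H^1(D,\cO_D)$ is surjective;
\item[(b)] there are admissible classes $v,v'$ such that the map $u\mapsto(v\cup u,v'\cup u)$ from $H^1(D,\cO_D)$ to $H^2(D,\cO_D)^{\oplus2}$ is injective.
\end{enumerate}
Then $\cD$ is the divisor of a holomorphic function on a neighborhood of $D$ in $\cX$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:def} (Step 1: Vanishing of the obstructions)}

Let $I$ be the ideal of $D$ in $\cX$, and $D^{(n)}$ the subspace defined by $I^n$. We construct compatible trivializations of $[\cD]$ on all $D^{(n)}$. Suppose that
\[
w_i/w_j=1+o_{ij},\qquad o_{ij}\in I^n,
\]
as is the case for $n=1$. Then the $w_j$ glue to a function $w$ on $D^{(n+1)}$. Since $(w_j,s)$ is a regular sequence, $I^l/I^{l+1}=\cO_D\otimes S^l$, where $S^l$ is the space of homogeneous polynomials of degree $l$ in $(w,s)$. The $o_{ij}$ define a class $o\in H^1(D,\cO_D)\otimes S^n$.

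By (a) and induction on $l\leq n$, each class in $H^1(D,\cO_\cX/I^l)$ is a sum of products of a class in $H^1(D,\C)$ with a polynomial in $(w,s)$; this is the argument of \cite{DJ}. Such products are defined on $D^{(n+1)}$. Hence
\[
H^1(D,\cO_\cX/I^{n+1})\longrightarrow H^1(D,\cO_\cX/I^n)
\]
is surjective. By the exponential sequence, every topologically trivial line bundle on $D^{(n)}$ extends to $D^{(n+1)}$.

Take $E$ of slope $v$ with $L_E$ topologically trivial. By (\ref{eq:g}),
\[
g_{ij}\,g_{jk}\,g_{ik}^{-1}\equiv1-v_{ij}\,o_{jk}\pmod{I^{n+1}}.
\]
So $\{g_{ij}\}$ defines a topologically trivial line bundle on $D^{(n)}$, and the obstruction to extending it to $D^{(n+1)}$ is $-v\cup o\in H^2(D,\cO_D)\otimes S^n$. Therefore $v\cup o=0$. Likewise $v'\cup o=0$, and $o=0$ by (b). Write $o_{ij}\equiv f_i-f_j$ modulo $I^{n+1}$ with $f_j\in I^n$. Replacing $w_j$ by $(1-f_j)w_j$ completes the inductive step.

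\subsection{Proof of Proposition \ref{prop:def} (Step 2: Convergence)}

We use the Douady space $H$ of compact subspaces of $\cX$ \cite{D}, as Hirschowitz does in \cite{H}. Its tangent space at $D$ is ${\rm Hom}(I/I^2,\cO_D)=\C^{d+1}$. Let $B^{(n)}\subset\C^{d+1}$ be defined by the $n$-th power of the maximal ideal at the origin. The map $(w,s)\colon D^{(n)}\to B^{(n)}$ is flat, since locally it is a base change of $(w_j,s)$. Its graph is classified by a map $B^{(n)}\to H$, which is bijective on tangent spaces for $n\geq2$ and is thus an embedding. As $n$ is arbitrary, $H$ is smooth of dimension $d+1$ at $D$, with infinitesimal neighborhoods $B^{(n)}$.

The map from the universal family to $\cX$ is consequently an isomorphism on all infinitesimal neighborhoods of $D$, and hence on a neighborhood of $D$. So $D$ is a fiber of a proper map $V\to H$, after shrinking $H$. By Step 1, $\cO(-\cD)$ has a formal section along this fiber which generates it. Grauert's comparison theorem gives a holomorphic section with the same restriction to $D$. This section is the required function. \qed

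\section{Injectivity of the restriction $\varinjlim H^1(V,\cO_V)\to H^1(D,\cO_D)$}\label{sec:inj}

Let $D$ be a compact connected normal crossing hypersurface in a complex manifold $X$, and put $\cH:=\varinjlim_VH^1(V,\cO_V)$. Let $v=[\{v_{ij}\}]\in H^1(D,\Z)$ be a class with non-zero image in $H^1(D,\cO_D)$. For $\chi\in{\rm U}(1)$, we write $\cO_\chi$ for the flat bundle with transition functions $\chi^{v_{ij}}$.

\begin{proposition}\label{prop:inj}
Assume that $H^0(D,\cO_\chi)=H^1(D,\cO_\chi)=0$ for all $\chi\neq1$, and that $N_{D/X}=\cO_t$, where $t$ satisfies Brjuno's condition. Then $D$ has local defining functions $w_j$ with $w_i=t^{v_{ij}}w_j$, and the restriction $\cH\to H^1(D,\cO_D)$ is injective.
\end{proposition}

For a cycle of rational curves and Diophantine $t$, these assertions are \cite[Theorem 1.4]{K1} and \cite[Proposition 3.1]{K2}. We prove both at once.

\subsection{Notation}

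Put $t_{ij}:=t^{v_{ij}}$. Choose local defining functions $x_j$ of $D$ with $x_i/x_j=t_{ij}e^{\alpha_{ij}}$ and $\alpha_{ij}|_D=0$. Represent a given class in the kernel of $\cH\to H^1(D,\cO_D)$ by a cocycle $\{\alpha'_{ij}\}$ vanishing on $D$. It suffices to show that the $\C^2$-valued cocycle $A_{ij}:=(\alpha_{ij},\alpha'_{ij})$ is a coboundary near $D$.

After a refinement, the covering consists of finitely many coordinate polydiscs $V_j$, whose coordinates extend beyond their closures, with $x_j=z_1\cdots z_m$ for some $m=m(j)$. Put $U_j:=D\cap V_j$, and take $U_j^*\Subset U_j$ which still cover $D$. We may assume that $|A_{ij}|\leq M$ on $V_i\cap V_j\cap\Omega$ for a neighborhood $\Omega$ of $D$. All norms below are supremum norms.

For $J\subset\{1,\dots,m\}$, let $\pi_J$ be the map which sets the coordinates $z_l$, $l\in J$, equal to zero. A holomorphic function $f$ on $U_j$ has the extension
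\[
\widehat f:=\sum_{J\neq\emptyset}(-1)^{|J|+1}f\circ\pi_J
\]
to $V_j$, and $\|\widehat f\|\leq2^{\dim X}\|f\|$. We need a version of \cite[Lemma 4]{U1}.

\begin{lemma}\label{lem:ueda}
For a holomorphic cochain $f=\{(U_j,f_j)\}$, put $(\delta_\chi f)_{ij}:=f_i-\chi^{v_{ij}}f_j$. There is a constant $K$ such that $|1-\chi|\,\|f\|\leq K\|\delta_\chi f\|$ for all $f$ and all $\chi\in{\rm U}(1)\setminus\{1\}$.
\end{lemma}

\begin{proof}
Since the $U_j^*$ cover $D$, the cochain $f$ is bounded whenever $\delta_\chi f$ is. If the lemma fails, there are sequences with $\|f^\nu\|=1$ and $\|\delta_{\chi_\nu}f^\nu\|=o(|1-\chi_\nu|)$. We may assume that $\chi_\nu\to\chi$ and that $f^\nu\to f$ locally uniformly. Comparing $f_i^\nu$ with $f_j^\nu$ on $U_i\cap U_j^*$, we see that the convergence is uniform. Thus $f$ is a non-zero section of $\cO_\chi$, so $\chi=1$ and $f$ is a non-zero constant. It follows that $\delta_1f^\nu/(\chi_\nu-1)$ tends to $\{f\,v_{ij}\}$. The space of coboundaries is closed, because $H^1(D,\cO_D)$ is finite dimensional. Hence $v$ vanishes in $H^1(D,\cO_D)$, a contradiction.
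\end{proof}

\subsection{Proof of Proposition \ref{prop:inj} (Step 1: The formal solution)}

We look for holomorphic maps $f_{j,\nu}\colon U_j\to\C^2$, $\nu\geq1$, such that the solution $(F_j,y_j)$ of
\begin{equation}\label{eq:F}
F_j=\sum_\nu\widehat f_{j,\nu}\,y_j^\nu,\qquad x_j=y_j\exp F_j^{(1)}
\end{equation}
satisfies $F_i-F_j=A_{ij}$. Here $F_j^{(1)}$ is the first component of $F_j$.

Suppose that the $f_{j,\nu}$ with $\nu<n$ have been chosen, and that $F_i-F_j\equiv A_{ij}$ modulo $x_i^n$ when the sum in (\ref{eq:F}) is taken over $\nu<n$. This holds for $n=1$. Then $y_i\equiv t_{ij}y_j$ modulo $x_i^{n+1}$. The functions
\[
h_{ij}:=\bigl((A_{ij}-F_i+F_j)/y_i^n\bigr)\big|_D
\]
form a cocycle with values in $\cO_{t^{-n}}^{\oplus2}$. By assumption, we can write $h_{ij}=f_{i,n}-t_{ij}^{-n}f_{j,n}$. Adding the terms $\widehat f_{j,n}y_j^n$ changes $y_j$ only modulo $x_j^{n+1}$, so the congruence now holds modulo $x_i^{n+1}$. Note that, before this addition,
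\begin{equation}\label{eq:h}
A_{ij}-F_i+F_j\equiv A_{ij}-\sum_{\nu<n}\bigl(\widehat f_{i,\nu}-t_{ij}^{-\nu}\widehat f_{j,\nu}\bigr)y_i^\nu\pmod{x_i^{n+1}}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:inj} (Step 2: A majorant series)}

Fix $\varepsilon<1$ smaller than the radii of all the polydiscs. We take it so small that a point of $V_i$ lies in $V_j\cap\Omega$ whenever its coordinates differ by at most $2\varepsilon$ from those of a point of $U_i\cap U_j^*$. Put $\rho:=\varepsilon^{\dim X}$. Define convergent power series $\Xi(y,B)$ and $\Psi(y,B)$ by
\[
\Xi=y\exp\frac{B}{1-\Xi/\rho},\qquad\Psi:=(M+2B)\frac{\Xi}{\rho-\Xi}.
\]
Both have non-negative coefficients and are divisible by $y$. For $B(y)=\sum_{\nu\geq1}B_\nu y^\nu$, the coefficient $\Psi_n$ of $y^n$ in $\Psi(y,B(y))$ therefore depends only on $B_1,\dots,B_{n-1}$. We claim that
\begin{equation}\label{eq:claim}
\|\widehat f_{j,\nu}\|\leq B_\nu\ \text{ for all $j$ and all $\nu<n$}\quad\Longrightarrow\quad\|h_{ij}\|\leq2\Psi_n.
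\end{equation}

By the cocycle relation, it is enough to prove $|h_{ij}(p)|\leq\Psi_n$ for $p\in U_i\cap U_j^*$. We use the coordinates of $V_i$, and may assume that $z_1(p)=0$. Let those coordinates $z_l$, $2\leq l\leq m$, with $|z_l(p)|<\varepsilon$ vary in $\{|z_l|\leq\varepsilon\}$, keeping the others fixed. The maximum principle gives a point $q$ of this polydisc with $|h_{ij}(p)|\leq|h_{ij}(q)|$ and $|z_l(q)|\geq\varepsilon$ for all $2\leq l\leq m$.

The disc $\{|z_1|\leq\varepsilon\}$ through $q$ lies in $V_i\cap V_j\cap\Omega$. On it, $x=x_i$ is a coordinate whose range contains $\{|x|\leq\rho\}$. Writing $\ll$ for coefficientwise majorization, Cauchy's inequalities give
\[
A_{ij}\ll\frac{Mx}{\rho-x},\qquad\widehat f_{i,\nu},\ \widehat f_{j,\nu}\ll\frac{B_\nu}{1-x/\rho}.
\]
By (\ref{eq:F}), $x\ll\Xi(y,B(y))$ as a series in $y=y_i$. The value $h_{ij}(q)$ is the coefficient of $y^n$ in the right-hand side of (\ref{eq:h}). The values of $\widehat f_{i,\nu}$ and $\widehat f_{j,\nu}$ at $x=0$ do not contribute to it, because $\nu<n$. The other terms are majorized by $\Psi(y,B(y))$. This proves (\ref{eq:claim}).

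Put $\varepsilon_n:=|1-t^n|/2$ and $C:=2^{\dim X}K$, and define $B(y)$ recursively by
\begin{equation}\label{eq:B}
\varepsilon_nB_n=C\,\Psi_n\qquad(n\geq1).
\end{equation}
By (\ref{eq:claim}), Lemma \ref{lem:ueda} and induction, $\|\widehat f_{j,n}\|\leq B_n$ for all $n$.

\subsection{Proof of Proposition \ref{prop:inj} (Step 3: Convergence)}

We follow the counting argument of Siegel \cite{S} and Brjuno \cite{B}. The solution $\sigma=\sum\sigma_ny^n$ of $\sigma=C\Psi(y,\sigma)$ converges by the implicit function theorem. Consider rooted trees whose vertices are labelled by positive integers, such that the root has label $n$ and each label exceeds the sum of the labels of its children. Such a tree has at most $n$ vertices. Let $\delta_n$ be the maximum, over these trees, of the product of $\varepsilon_l^{-1}$ over all the labels $l$. Then (\ref{eq:B}) gives $B_n\leq\delta_n\sigma_n$ by induction.

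Call a label $l$ {\it $m$-small} if $|1-t^l|<d(m)/2$. Such a label exceeds $m$, and two distinct ones differ by more than $m$. The $m$-small vertices of a tree form a forest under the relation of descent. Give each vertex of this forest a weight, equal to its label minus the sum of the labels of its children in the forest. The weights are positive, and their sum is at most $n$. A vertex with at most one child has weight greater than $m$, and there are no more vertices with several children than leaves. So there are at most $2n/m$ vertices which are $m$-small. Grouping the vertices according to the largest $j$, if any, for which they are $2^j$-small, we get
\[
\frac1n\log\delta_n\leq\log\frac4{d(1)}+\sum_{j\geq0}\frac2{2^j}\log\frac4{d(2^{j+1})}<\infty.
\]

Hence $B(y)$ converges. By the implicit function theorem, (\ref{eq:F}) defines holomorphic $F_j$ and $y_j$ near $U_j$, and $F_i-F_j=A_{ij}$ by Step 1. The first component says that $y_i=t_{ij}y_j$. The second says that the given class is zero in $\cH$. \qed

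\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{Reduction to a reduced divisor with simple normal crossings}\label{sec:red}

By Hironaka's theorem, we can make the support of $D$ a simple normal crossing divisor by blowing up. Since $[D]$ is topologically trivial on $V$, for every $k\geq1$ we have $[D]=L^k$ with $L$ topologically trivial. Consider the normalization of the $k$-fold cyclic covering of $V$ in the total space of $L$, branched along $D$. Locally this is the normalized base change $y^k=z_1^{m_1}\cdots z_l^{m_l}$. By semistable reduction \cite[Chapters II and III]{KKMS}, for a suitable $k$ it has a projective toroidal resolution on which ${\rm div}\,y$ is reduced and has simple normal crossings. This resolution is prescribed by a subdivision of the associated polyhedral complex. It is unaffected by multiplying $y$ by a unit, so no global equation of $D$ is needed.

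Let $D_1$ be a connected component of ${\rm div}\,y$. It has a K\"ahler neighborhood $V_1$ with a proper, generically finite surjection $\pi\colon V_1\to V$. We have $kD_1=\pi^*D$, and $[D_1]=\pi^*L$ is topologically trivial. The trace map shows that $\pi^*\colon H^*(|D|,\Q)\to H^*(D_1,\Q)$ is injective. Moreover $\pi^*W(D)\subset W(D_1)$, since every component of $D_1$ has a finite cover which maps to the normalization of $|D|$. So $D_1$ satisfies the assumptions of the theorem. If $D_1$ is fibered, then taking the norm of a defining function shows that $D$ is fibered. The same remarks apply to finite unramified coverings of $V$.

From now on, $D=\sum D_i$ is reduced with simple normal crossings. Then $v,v'\in H^1(\Delta,\Q)$ have non-zero product in $H^2(\Delta,\Q)$, and $n:=\dim D\geq2$.

\subsection{The index theorem on $D$}

Let $\omega$ be the K\"ahler class. An edge $\epsilon$ and a triangle $\tau$ of $\Delta$ correspond to connected components $D_\epsilon$ and $D_\tau$ of double and triple intersections. On $D_i$, we write $x\cdot y:=\int_{D_i}x\,y\,\omega^{n-2}$. Put $|\tau|:=\int_{D_\tau}\omega^{n-2}>0$. Since $[D]$ has degree zero on $D_\epsilon$, we have
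\begin{equation}\label{eq:triple}
(D_\epsilon\cdot D_\epsilon)_{D_i}+(D_\epsilon\cdot D_\epsilon)_{D_j}+\sum_{\tau\supset\epsilon}|\tau|=0
\end{equation}
for each edge $\epsilon$ joining $i$ and $j$.

Let $\mathcal N$ be the space of tuples $x=(x_i)$, $x_i\in H^{1,1}(D_i,\R)$, such that $x_i\cdot D_\epsilon=x_j\cdot D_\epsilon$ for each such edge. It contains $\omega$. Put $Q(x,y):=\sum_ix_i\cdot y_i$. For a real simplicial $1$-cocycle $h$ on $\Delta$, define
\[
[h]_i:=\sum_\epsilon h(\epsilon)\,D_\epsilon\in H^{1,1}(D_i,\R),
\]
where $\epsilon$ runs over the oriented edges starting at $i$. By (\ref{eq:triple}) and the cocycle condition, $[h]\in\mathcal N$. Since $h$ changes sign with the orientation, $Q([h],x)=0$ for all $x\in\mathcal N$.

\begin{lemma}\label{lem:index}
If $x\in\mathcal N$ and $Q(x,\omega)=Q(x,x)=0$, then $x=[\delta c]$ for a real function $c$ on the vertices. In particular, $Q(x,\cdot)=0$ on $\mathcal N$.
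\end{lemma}

\begin{proof}
The equations $[\delta c]_i\cdot\omega=x_i\cdot\omega$ form a Laplace equation with positive weights on a connected graph. It is solvable because $Q(x,\omega)=0$. Then $x':=x-[\delta c]$ is primitive on each $D_i$, and $Q(x',x')=0$. The Hodge index theorem on the $D_i$ gives $x'=0$.
\end{proof}

Call a cocycle $h$ {\it balanced} if $[h]=0$. Applying Lemma \ref{lem:index} to $x=[h]$, we see that every class in $H^1(\Delta,\R)$ has a balanced representative. This is a system of linear equations over $\Q$, so a rational class has a rational balanced representative.

For balanced $h$, put $(\eta_h)_i:=\sum_\epsilon h(\epsilon)^2D_\epsilon$, with $\epsilon$ as before. Let $\epsilon$ go from $i$ to $j$. For a triangle $\tau\supset\epsilon$ with third vertex $l$, write $h_{ij},h_{il},h_{jl}$ for the values of $h$ on its sides. The equation $[h]_i\cdot D_\epsilon=0$ gives
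\[
(\eta_h)_i\cdot D_\epsilon=\sum_{\tau\supset\epsilon}|\tau|\,(h_{il}^2-h_{ij}h_{il})=\sum_{\tau\supset\epsilon}|\tau|\,h_{il}h_{jl}.
\]
This is symmetric in $i$ and $j$, so $\eta_h\in\mathcal N$. Clearly $Q(\eta_h,\omega)>0$ if $h\neq0$.

\begin{lemma}\label{lem:eta}
For balanced cocycles $h$ and $k$, we have $Q(\eta_h,\eta_k)=0$ if and only if the cup product of their classes vanishes in $H^2(\Delta,\R)$.
\end{lemma}

\begin{proof}
Let $h_1,h_2,h_3$ be the values of $h$ on the cyclically oriented sides of $\tau$, and similarly for $k$. Put $\kappa(\tau):=h_1k_2-h_2k_1$. The cocycle $\kappa$ represents twice the cup product. By (\ref{eq:triple}) and $\sum h_p=\sum k_p=0$,
\[
Q(\eta_h,\eta_k)=\sum_\tau|\tau|\Bigl(\sum_{p\neq q}h_p^2k_q^2-\sum_ph_p^2k_p^2\Bigr)=2\sum_\tau|\tau|\,\kappa(\tau)^2.
\]
If this is zero, then $\kappa=0$. Conversely, suppose that $\kappa=\delta\beta$. Then
\[
\sum_\tau|\tau|\,\kappa(\tau)^2=\sum_\epsilon\beta(\epsilon)\sum_{\tau\supset\epsilon}|\tau|\,\kappa(\tau),
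\]
where each edge is given one orientation and $\tau$ is oriented by $\epsilon$. We have $\kappa(\tau)=h_{ij}k_{il}-k_{ij}h_{il}$. So the inner sum equals $(h_{ij}[k]_i-k_{ij}[h]_i)\cdot D_\epsilon=0$.
\end{proof}

The next lemma is a degenerate form of the Castelnuovo--de Franchis argument.

\begin{lemma}\label{lem:ann}
If $u\in H^1(D,\cO_D)$ and $v\cup u=v'\cup u=0$ in $H^2(D,\cO_D)$, then $u=0$.
\end{lemma}

\begin{proof}
Let $h$ and $h'$ be balanced representatives of $v$ and $v'$. Assuming $u\neq0$, we find $x\in\mathcal N$ with
\begin{equation}\label{eq:x}
Q(x,\omega)>0,\qquad Q(x,x)=Q(x,\eta_h)=Q(x,\eta_{h'})=0.
\end{equation}

Suppose first that $u$ vanishes on all the $D_i$. Then $u\in H^1(\Delta,\C)$. Its products with $v$ and $v'$ vanish in $H^2(\Delta,\C)$, which injects into $H^2(D,\cO_D)$. The real or the imaginary part of $u$ is non-zero; let $k$ be its balanced representative. By Lemma \ref{lem:eta}, $x=\eta_k$ satisfies (\ref{eq:x}).

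Otherwise, write $u|_{D_i}=\overline{\alpha_i}$ with holomorphic $1$-forms $\alpha_i$, not all zero. These forms agree on the double intersections. So $x:=(\sqrt{-1}\,\alpha_i\wedge\overline{\alpha_i})_i$ lies in $\mathcal N$, with $Q(x,\omega)>0$ and $Q(x,x)=0$. Consider the spectral sequence of the resolution
\[
0\to\cO_D\to\bigoplus_i\cO_{D_i}\to\bigoplus_\epsilon\cO_{D_\epsilon}\to\cdots.
\]
The class of $v\cup u$ in $E_\infty^{1,1}\subset E_2^{1,1}$ is represented by $(h(\epsilon)\,u|_{D_\epsilon})_\epsilon$. As it vanishes, there are holomorphic $1$-forms $\beta_i$ on $D_i$ such that $h(\epsilon)\alpha_i=\beta_j-\beta_i$ on $D_\epsilon$ for each edge $\epsilon$ from $i$ to $j$. Summing over the oriented edges, we get
\begin{align*}
Q(x,\eta_h)&=\sum_\epsilon h(\epsilon)\int_{D_\epsilon}\sqrt{-1}\,(\beta_j-\beta_i)\wedge\overline{\alpha_i}\wedge\omega^{n-2}\\
&=-2\sum_i[h]_i\cdot(\sqrt{-1}\,\beta_i\wedge\overline{\alpha_i})=0.
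\end{align*}
The same holds for $h'$, so (\ref{eq:x}) is again satisfied.

Now choose $\lambda\in\R$ with $Q(\eta_h-\lambda x,\omega)=0$. Since $Q(\eta_h,\eta_h)=0$ by Lemma \ref{lem:eta}, we can apply Lemma \ref{lem:index} to $\eta_h-\lambda x$. It gives $Q(\eta_h,\eta_{h'})=\lambda Q(x,\eta_{h'})=0$. By Lemma \ref{lem:eta}, this contradicts $v\cup v'\neq0$.
\end{proof}

\subsection{Finiteness of the order of the normal bundle}

Replacing $v$ and $v'$ by multiples, we may assume that $h$ and $h'$ are integral. Let $V'\to V$ be the covering induced by the universal covering $\widetilde\Delta\to\Delta$, and let $\widetilde h$ be an integral primitive of $h$ on the vertices of $\widetilde\Delta$. The divisor $E:=\sum\widetilde h(i)D_i'$, summed over the components of the preimage of $D$, has slope $v$. The rational Chern class of $[E]$ on $D'_i$ is $[h]_i=0$.

We use the notation of (\ref{eq:g}). Since $N_{D/X}$ is topologically trivial, we may write $(w_i/w_j)|_D=\exp(2\pi\sqrt{-1}\,u_{ij})$ with a cocycle $u$ of $\cO_D$. By (\ref{eq:g}),
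\[
\theta:=\frac1{2\pi\sqrt{-1}}\,\delta\log g|_D+v\cup u
\]
is an integral $2$-cocycle, whose image in $H^2(D,\cO_D)$ is $v\cup u$. Near a component of $D$, we have $v_{ij}=c_i-c_j$ with integers $c_j$. On that component,
\[
g_{ij}=\frac{e_iw_i^{-c_i}}{e_jw_j^{-c_j}}\exp(2\pi\sqrt{-1}\,c_iu_{ij}).
\]
So $\theta$ restricts there to the Chern class of $[E]$, and $\theta\in W_1H^2(D,\Q)$. Define $\theta'$ from $v'$ in the same way.

Consider the morphism of mixed Hodge structures
\[
\phi\colon H^1(D,\Q)\to(W_1H^2(D,\Q))^{\oplus2},\qquad y\mapsto(v\cup y,\,v'\cup y).
\]
If $\widetilde u\in H^1(D,\C)$ lifts $u$, then $(\theta,\theta')-\phi(\widetilde u)\in F^1$. Thus the image of $(\theta,\theta')$ in ${\rm coker}\,\phi$ is a rational class in $F^1$. The weights of ${\rm coker}\,\phi$ are at most one, so $(\theta,\theta')=\phi(y)$ for some $y\in H^1(D,\Q)$. By Lemma \ref{lem:ann}, $u$ is the image of $y$ in $H^1(D,\cO_D)$. Hence $N_{D/X}$ has finite order.

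\subsection{End of the proof}

Pass to the finite unramified covering which trivializes $N_{D/X}$, as permitted by \S\ref{sec:red}. We can then take $u=0$ above, and $\theta=c_1(L_E)$ lies in $W_1\cap F^1$. So it is a torsion class, and a multiple of $v$ is admissible. The same holds for $v'$. Condition (a) of Proposition \ref{prop:def} holds by \S\ref{sec:MHS}, and condition (b) holds by Lemma \ref{lem:ann}. That proposition, with $d=0$, shows that $D$ is fibered. \qed

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Let $\widetilde V\to V'\to V$ be the coverings which extend $\widetilde D\to D'\to D$. We construct the functions $w$, $\zeta$ and $z$ of the standard model on $\widetilde V$.

\subsection{Construction of $w$}\label{sec:w}

The divisor $E_\mu:=\sum_kk_\mu D_k'$ on $V'$ has slope $v_\mu\colon\bar\gamma\mapsto\bar\gamma_\mu$. By Lemma \ref{lem:N}, $[D']$ is trivial on $D'_k$. Therefore
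\begin{equation}\label{eq:int}
[E_\mu]|_{D'_k}\cong\Bigl[\sum_{l\neq k}(l_\mu-k_\mu)\,D'_l\cap D'_k\Bigr],
\end{equation}
which does not depend on the embedding.

Let $r\geq2$. In the fibered model defining $D$, the function $z_\mu$ shows that $L_{E_\mu}$ is given by a character of $\Pi$. By (\ref{eq:int}) and Lemma \ref{lem:coh} (3), the same is true for $D\subset X$. As $\Pi$ is free abelian, $L_{E_\mu}$ is topologically trivial. So $v_1$ and $v_2$ are admissible. By Lemma \ref{lem:coh} (1), they are linearly independent elements of degree one in the exterior algebra $H^*(D,\cO_D)$, and conditions (a) and (b) of Proposition \ref{prop:def} hold. We obtain a holomorphic function $w$ on $V$ with divisor $D$, which we may assume to be proper over a disc. In this case, put $R:=\C\{w\}$.

Let $r=1$. By Lemma \ref{lem:coh}, Proposition \ref{prop:inj} applies to the class $v$ with $v(\Lambda)=0$ and $v(\gamma_0)=1$. It gives a holomorphic function $w$ on $V'$ with divisor $D'$ and $\gamma_0^*w=tw$. In this case, put $R:=\C$.

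In both cases there is a natural map ${\rm Hom}(\Pi,R)=H^1(D,\C)\otimes R\to\cH$.

\begin{lemma}\label{lem:lift}
If $\xi\in\cH$ and $\beta\in{\rm Hom}(\Pi,\C)$ have the same image in $H^1(D,\cO_D)$, then $\xi$ is the image of an element of ${\rm Hom}(\Pi,R)$ whose value at $w=0$ is $\beta$.
\end{lemma}

\begin{proof}
For $r=1$, this is the injectivity in Proposition \ref{prop:inj}. For $r\geq2$, $\cH$ is a finitely generated $R$-module by Grauert's direct image theorem, and the kernel of $\cH\to H^1(D,\cO_D)$ is $w\cH$. By Lemma \ref{lem:coh} (1) and Nakayama's lemma, $H^1(D,\C)$ generates $\cH$. The assertion follows, since $\xi-\beta\in w\cH$.
\end{proof}

\subsection{Construction of $\zeta$ and $z$}

The coordinate $\zeta$ of $\widetilde D$ shows that $b(0)\in{\rm Hom}(\Pi,\C^a)$ vanishes in $H^1(D,\cO_D)^{\oplus a}$. Apply Lemma \ref{lem:lift} with $\xi=0$. We get $b'\in{\rm Hom}(\Pi,R^a)$ with $b'(0)=b(0)$, and a holomorphic map $\zeta'\colon\widetilde V\to\C^a$ with
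\[
\gamma^*\zeta'=\zeta'+b'_\gamma.
\]
On $\widetilde D$, the difference $\zeta'-\zeta$ is $\Pi$-invariant and hence constant. We normalize it to be zero.

Let $\Gamma$ act on the sheaf $\cO_{V'}(-E_\mu)$ by $f\mapsto w^{-\bar\gamma_\mu}\gamma^*f$. When $r=1$, we use this formula for the generator $\gamma_0$ only. The sheaf descends to a line bundle $\mathcal L_\mu$ on $V$. In the fibered model defining $D$, the restriction of the corresponding bundle to $D$ has a frame on $\widetilde D$ which transforms by the character $c_\mu(0)$. By (\ref{eq:int}) and Lemma \ref{lem:coh} (3), $\mathcal L_\mu|_D$ has a frame transforming by a character which agrees with $c_\mu(0)$ on $\Lambda$. In particular, $\mathcal L_\mu$ is topologically trivial.

By the exponential sequence and Lemma \ref{lem:lift}, $\mathcal L_\mu$ has a frame on $\widetilde V$ transforming by a homomorphism $c'_\mu\colon\Pi\to R^*$ whose value at $w=0$ is that character. This frame is a meromorphic function $z'_\mu$ on $\widetilde V$ with divisor $\sum_kk_\mu\widetilde D_k$. Thus $z'=(z'_\mu)$ satisfies
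\[
\gamma^*z'=c'_\gamma\,w^{\bar\gamma}z',\qquad c'_\lambda(0)=c_\lambda(0)\quad(\lambda\in\Lambda).
\]
The first equation holds for all $\gamma\in\Pi$ if $r\geq2$, and for $\gamma\in\Lambda\cup\{\gamma_0\}$ if $r=1$. In the latter case, we multiply $w$ by an $\ell$-th root of $c'_{\gamma_0}$ to arrange that $c'_{\gamma_0}=1$.

\subsection{Comparison with the standard model}

Put $\Phi:=(\zeta',z',w)$. The monomial $z'^{\,m}w^l$ has order $\langle m,k\rangle+l$ along $\widetilde D_k$, as does $z^mw^l$ along $P_k$. Hence $\Phi$ extends to a holomorphic map $\widetilde V\to\C^a\times P$, and the divisor $\C^a\times P_k$ pulls back to $\widetilde D_k$.

On $\widetilde D_k$, the function $z'_\mu w^{-k_\mu}$ has the same divisor and the same transformation law under $\Lambda$ as the toric coordinate $z_\mu w^{-k_\mu}$ of $P_k$. Their ratio is a holomorphic function on the compact manifold $D'_k$, and is thus a non-zero constant. So $\Phi|_{\widetilde D_k}$ is multiplication by an element of $(\C^*)^r$. It follows that $\Phi$ is a local biholomorphism at each point of $\widetilde D$, and that it maps each stratum bijectively onto the corresponding stratum.

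By construction, $\Phi$ is equivariant for the action of Example \ref{ex:fib} with data $(b',c')$ if $r\geq2$, and for the action of Example \ref{ex:tw} if $r=1$. The induced map from $V$ to the model is a local biholomorphism along the compact set $D$, and maps $D$ bijectively onto $\{w=0\}$. It is therefore a biholomorphism between neighborhoods of these divisors. \qed

\section{Fibrations of compact manifolds and their deformations}\label{sec:app}

We first note that a local fibration of a compact manifold is global.

\begin{lemma}\label{lem:global}
Let $D$ be a fibered divisor in a compact connected complex manifold $X$. Then a positive multiple of $D$ is a fiber of a holomorphic map $X\to\mathbb P^1$.
\end{lemma}

\begin{proof}
Let $w$ be a function near $|D|$ whose divisor is a multiple of $D$. The principal parts $w^{-1},w^{-2},\dots$ define classes in the finite dimensional space $H^1(X,\cO_X)$, so a non-trivial linear combination of these classes is zero. This gives a meromorphic function $f$ on $X$, holomorphic outside $|D|$, such that $1/f$ is a unit times a positive power of $w$ near $|D|$.
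\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) As in \S\ref{sec:red}, we may blow up and assume that $D=\sum m_iD_i$ has simple normal crossing support. The nef classes $c_1([D])|_{D_i}$ have non-negative degrees, and the sum of these degrees with weights $m_i$ is zero. So all these classes vanish. The Chern class of $N_{D/X}$ then lies in $W_1\cap F^1$ and is a torsion class. Apply Theorem \ref{thm:A} and Lemma \ref{lem:global} to a multiple of $D$.

(ii) By Theorem \ref{thm:B} and Lemma \ref{lem:global}, Stein factorization gives a map from $X$ onto a curve whose fibers near $D$ are complex tori. All its smooth fibers are then tori, since a deformation in the large of a complex torus is a complex torus \cite{C}.

Let $r=\dim D$, and let $s\colon\cX\to S$ be a deformation of $X$. By resolving the singularities of $S$, we may assume that $S$ is a polydisc. Let $V'$ be the $\Gamma$-covering of a neighborhood of $D$ in $\cX$. Each $D'_k$ is a compact toric manifold. Since $N_{D/X}$ is trivial, its normal bundle in $V'\cap\{s=0\}$ is
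\[
\Bigl[-\sum_{l\neq k}D'_l\cap D'_k\Bigr]=K_{D'_k}.
\]
As $r\geq2$, we have $H^1(D'_k,K_{D'_k})\cong H^{r-1}(D'_k,\cO)^*=0$. By Kodaira's stability theorem \cite{Ko}, a compact submanifold whose normal bundle has vanishing $H^1$ extends to all nearby fibers. So $D'_k$ extends to a smooth hypersurface $\cD'_k\subset V'$, proper over $S$ after shrinking. We choose such an extension for one $k$ in each $\Gamma$-orbit and translate it by $\Gamma$.

The sum $\sum\cD'_k$ descends to a divisor $\cD$ with $\cD|_X=D$, and $\sum k_\mu\cD'_k$ has slope $v_\mu$. The assumptions of Proposition \ref{prop:def} were checked in \S\ref{sec:w}. So $\cD={\rm div}\,w$ for a function $w$ near $D$ in $\cX$, and $(w,s)$ is proper over a neighborhood of the origin. Fix a small $w_0\neq0$. The fiber over $(w_0,0)$ is a smooth torus, and hence so is the fiber over $(w_0,s_0)$ for all small $s_0$. The latter is a fibered divisor in $\{s=s_0\}$. We conclude by Lemma \ref{lem:global} as before.
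\end{proof}

In Example \ref{ex:curve}, the cup product on $W(D)$ vanishes because the divisor comes from a curve. We do not know whether this is the only possibility.

\begin{question}
Let $D$ be a divisor with compact connected support and topologically trivial normal bundle in a K\"ahler manifold. Assume that $\dim W(D)\geq2$ and that $D$ is not fibered. Up to modifications and finite coverings of a neighborhood, is a multiple of $D$ the pull-back of a curve in a surface?
\end{question}

\begin{thebibliography}{KKMS}

\bibitem[A]{A} V. I. Arnol'd, Bifurcations of invariant manifolds of differential equations and normal forms of neighborhoods of elliptic curves, Funct. Anal. Appl. 10 (1976), 249--259.

\bibitem[B]{B} A. D. Brjuno, Analytical form of differential equations, Trans. Moscow Math. Soc. 25 (1971), 131--288.

\bibitem[C]{C} F. Catanese, Deformation in the large of some complex manifolds, I, Ann. Mat. Pura Appl. 183 (2004), 261--289.

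\bibitem[CLPT]{CLPT} B. Claudon, F. Loray, J. V. Pereira and F. Touzet, Compact leaves of codimension one holomorphic foliations on projective manifolds, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 1457--1506.

\bibitem[D]{D} A. Douady, Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e, Ann. Inst. Fourier 16 (1966), 1--95.

\bibitem[DJ]{DJ} P. Du Bois and P. Jarraud, Une propri\'et\'e de commutation au changement de base des images directes sup\'erieures du faisceau structural, C. R. Acad. Sci. Paris S\'er. A 279 (1974), 745--747.

\bibitem[E]{E} P. Engel, Complex structures on $S^6$, arXiv:2609.38442.

\bibitem[F]{F} R. Friedman, Global smoothings of varieties with normal crossings, Ann. of Math. 118 (1983), 75--114.

\bibitem[GoS]{GoS} X. Gong and L. Stolovitch, On neighborhoods of embedded complex tori, Math. Ann. 391 (2025).

\bibitem[GrS]{GrS} P. Griffiths and W. Schmid, Recent developments in Hodge theory: a discussion of techniques and results, in: Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975, 31--127.

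\bibitem[H]{H} A. Hirschowitz, On the convergence of formal equivalence between embeddings, Ann. of Math. 113 (1981), 501--514.

\bibitem[Ka]{Ka} Y. Kawamata, Abundance theorem for minimal threefolds, Invent. Math. 108 (1992), 229--246.

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, Toroidal embeddings I, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Ko]{Ko} K. Kodaira, On stability of compact submanifolds of complex manifolds, Amer. J. Math. 85 (1963), 79--94.

\bibitem[K1]{K1} T. Koike, Ueda theory for compact curves with nodes, Indiana Univ. Math. J. 66 (2017), 845--876.

\bibitem[K2]{K2} T. Koike, Arnol'd's type theorem on a neighborhood of a cycle of rational curves, arXiv preprint, 2018.

\bibitem[Mi]{Mi} Y. Miyaoka, Abundance conjecture for 3-folds: case $\nu=1$, Compositio Math. 68 (1988), 203--220.

\bibitem[Mu]{Mu} D. Mumford, An analytic construction of degenerating abelian varieties over complete rings, Compositio Math. 24 (1972), 239--272.

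\bibitem[N]{N} A. Neeman, Ueda theory: theorems and problems, Mem. Amer. Math. Soc. 81 (1989), no. 415.

\bibitem[S]{S} C. L. Siegel, Iteration of analytic functions, Ann. of Math. 43 (1942), 607--612.

\bibitem[T]{T} B. Totaro, The topology of smooth divisors and the arithmetic of abelian varieties, Michigan Math. J. 48 (2000), 611--624.

\bibitem[U1]{U1} T. Ueda, On the neighborhood of a compact complex curve with topologically trivial normal bundle, J. Math. Kyoto Univ. 22 (1983), 583--607.

\bibitem[U2]{U2} T. Ueda, Neighborhood of a rational curve with a node, Publ. Res. Inst. Math. Sci. 27 (1991), 681--693.

\bibitem[V1]{V1} J. Viaclovsky, A two-parameter family of complex structures on $S^6$, arXiv:2609.33785.

\bibitem[V2]{V2} J. Viaclovsky, Combs and complex structures on the six-sphere, arXiv:2610.10451.

\end{thebibliography}

\end{document}
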